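\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,mathtools,amssymb,bm}
\usepackage[british]{babel}
\numberwithin{equation}{section}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ket}[1]{\lvert#1\rangle}
\newcommand{\bra}[1]{\langle#1\rvert}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\statement}[2]{\par\medskip\noindent\textbf{#1.} {\itshape #2}\par\medskip}

\title{\textbf{From the Haldane--Shastry ferromagnet \\ to an asymptotically free sigma model}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent At low temperature the Haldane--Shastry ferromagnet has an exponentially large correlation length. On that scale it is expected to be described by the inverse-square nonlinear sigma model, an asymptotically free field theory for which Lukyanov and Zamolodchikov conjectured the partition function.

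We construct this scaling limit on the circle for the $\mathit{SU}(r)$ chain, at any ratio of circumference to correlation length, and solve it. There are three main results. First, all thermal dynamical spin correlation functions converge, and the limits are the moments of a random field given by an explicit series. Second, for spin $1/2$ the partition function converges to the Lukyanov--Zamolodchikov Wronskian, and a related differential equation gives the dynamical structure factor at the lowest nonzero momentum. Third, the limit is asymptotically free: on a small circle it becomes a free field on the tangent space of a large $\mathbb{CP}^{r-1}$.
\end{abstract}

\tableofcontents

\section{Introduction}

Few interacting quantum magnets have a spectrum that can be listed by hand. One of them is the Haldane--Shastry chain \cite{Hal88,Sha88},
\begin{equation} \label{eq:H}
 H=\sum_{i<j}^N \frac{1-P_{ij}}{4\sin^2[\pi(i-j)/N]} \qquad\text{on}\quad \mathcal H=(\mathbb C^r)^{\otimes N} ,
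\end{equation}
where $P_{ij}$ exchanges two spins. Its energies are additive over `motifs' and its eigenspaces are Yangian multiplets \cite{Hal91,HH92,BG93}. Both facts descend from the spin-Calogero--Sutherland model by freezing, and Lamers and Serban \cite{LS22} derived the highest-weight eigenvectors along this route for any rank. In the antiferromagnetic ground state the dynamical two-point function is known as well \cite{HZ93,YS00}.

Positive temperature is harder, because all eigenstates contribute, including the Yangian descendants. There are form-factor expansions \cite{Pey03} and a hydrodynamic description \cite{BH24}, and the problem motivates recent work on norms and overlaps \cite{JLM26}. The \textbf{goal} of this paper is to compute all thermal spin correlation functions in the universal low-temperature regime of the ferromagnet~\eqref{eq:H}.
\medskip

\textbf{Background.} The decay of the couplings in \eqref{eq:H} is marginal for ferromagnetic order, and Haldane found that the susceptibility diverges exponentially at low temperature \cite{Hal91}. The classical counterpart is the sigma model for maps from the circle to a sphere, with action proportional to $\sum_m |m|\,|\phi_m|^2$ in terms of Fourier modes. Kosterlitz showed that it is perturbatively asymptotically free \cite{Kos76}. Hofstetter and Zwerger went to two loops and compared the outcome with the spin chain \cite{HoZ98}.

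The same theory is known as the `spherical brane'. For the target $S^2$, Lukyanov and Zamolodchikov conjectured that its partition function is a Wronskian of solutions of
\begin{equation} \label{eq:LZ}
 -\Psi''+\bigl(\kappa^2\,\E^{x^2/2}+q\bigr)\,\Psi=0 , \qquad q=h^2 ,
\end{equation}
where $\kappa$ measures the circumference and $h$ is the magnetic field \cite{LZ04}. (Their $\kappa$ is our $\kappa/\sqrt\pi$.) They tested this against asymptotic expansions. We are not aware of an earlier construction of the continuum field, or of a nonperturbative formula for its correlation functions.
\medskip

\textbf{In this paper} we obtain both from the spin chain. Fix $r\geqslant2$ and $\kappa>0$, and determine $\hbar=\hbar_N>0$ by
\begin{equation} \label{eq:scaling}
 \kappa\,\hbar=\E^{-R^2/2r} , \qquad R\equiv\hbar N/2 .
\end{equation}
Then $R\to\infty$ and $\hbar R\to0$ as $N\to\infty$. For a traceless $r\times r$ matrix $X$ and $\omega\equiv\E^{2\pi\I/N}$ put
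\begin{equation}
 \langle Y\rangle\equiv\frac{\Tr(\E^{-\hbar^2H}\,Y)}{\Tr\E^{-\hbar^2H}} , \qquad
 \phi^N_m(X,t)\equiv\hbar\sum_{j=1}^N\omega^{jm}\,\E^{\I\hbar tH}X_j\,\E^{-\I\hbar tH} .
\end{equation}
In units where the coupling at distance $d\ll N$ is $1/d^2$, the inverse temperature is $\beta=R^2/\pi^2$. Thus \eqref{eq:scaling} says that $N=\kappa\,\xi$ with $\xi=2\pi\sqrt\beta\,\E^{\pi^2\beta/2r}$.

The limiting field is built in three steps. Write
\begin{equation}
 \lambda(x)\equiv\kappa\,\E^{x^2/2r} , \qquad \Lambda(x)\equiv\int_0^x\lambda , \qquad \bar\alpha\equiv\frac{r+1}{2} .
\end{equation}
Integrals over $\mathbb R$ will be limits in probability of integrals over $[-M,M]$.
\begin{itemize}
\item Let $\sigma\colon\mathbb R\to\{1,\dots,r\}$ be the Markov process with uniform marginals whose `colour' increases by one, mod $r$, at the points of a Poisson process of intensity $\lambda$. Denote its expectation by $\EE_0$, and reweight it as
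\begin{equation} \label{eq:V}
 \EE[\,\cdot\,]\equiv\frac{\EE_0[\E^V\,\cdot\,]}{\EE_0[\E^V]} , \qquad V\equiv\frac1r\int x\,\bigl(\sigma(x)-\bar\alpha\bigr)\,\dd x .
\end{equation}
For $k\in\mathbb Z$ let $\mathcal X_k$ be the set of \emph{walls} at which the colour jumps from $k$ to $k+1$ mod $r$.
\item Define meromorphic functions, with index taken mod $r$, by
\begin{equation} \label{eq:F}
 F_\alpha(u)\equiv\lim_{M\to\infty}\ \prod_{(a,b)}\frac{b-u}{a-u} ,
\end{equation}
where $(a,b)$ runs over the maximal intervals of colour $\alpha$ in $(-M,M)$. To $x\in\mathcal X_k$ attach the positive numbers
\begin{equation} \label{eq:p}
 p_k^+(x)\equiv\lim_{u\to x}\,(x-u)\,F_{k+1}(u) , \qquad p_k^-(x)\equiv\lim_{u\to x}\frac{u-x}{F_k(u)} .
\end{equation}
\item Give each wall an independent uniform angle $\theta_x$, and set $\zeta(x,t)\equiv\sqrt{p_k^+(x)\,p_k^-(x)}\;\E^{\I\theta_x}$, multiplied by $\E^{-\I xt}$ if $x\in\mathcal X_0$. For integers $k<l$ put
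\begin{equation} \label{eq:Phi}
 \Phi^{kl}(t)\equiv\sum_{x_k\in\mathcal X_k}\cdots\!\!\sum_{x_{l-1}\in\mathcal X_{l-1}}\frac{\zeta(x_k,t)\cdots\zeta(x_{l-1},t)}{(x_{k+1}-x_k)\cdots(x_{l-1}-x_{l-2})} .
\end{equation}
Complete this by $\Phi^{lk}\equiv\overline{\Phi^{kl}}$ and $\Phi^{kk}\equiv\int(1_{\sigma(x)=k \bmod r}-1/r)\,\dd x$, and define
\begin{equation}
 \phi_m(X,t)\equiv\sum_{\alpha,\beta=1}^r X_{\alpha\beta}\,\Phi^{\alpha+rm,\,\beta}(t) .
\end{equation}
\end{itemize}

\statement{Theorem 1 (scaling limit)}{The series \eqref{eq:Phi}, summed over walls in $[-M,M]$, converge in every $L^q$, $q<\infty$, as $M\to\infty$. For all $n$, all $m_i\in\mathbb Z$, $t_i\in\mathbb R$ and traceless $X_i$,
\begin{equation} \label{eq:main}
 \lim_{N\to\infty}\bigl\langle\phi^N_{m_1}(X_1,t_1)\cdots\phi^N_{m_n}(X_n,t_n)\bigr\rangle=\EE\bigl[\phi_{m_1}(X_1,t_1)\cdots\phi_{m_n}(X_n,t_n)\bigr] .
\end{equation}
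The $\phi_m(X,t)$ are sub-Gaussian uniformly in $m$. They are the Fourier modes of a random distribution on the circle, whose law is determined by \eqref{eq:main} and invariant under $\mathit{SU}(r)$, rotations and time translations.}

\statement{Theorem 2 (differential equations)}{Let $r=2$, and let $\Psi_\pm$ solve \eqref{eq:LZ} with $\Psi_\pm(x)\sim\exp(-x^2/8\mp\Lambda(x))$ as $x\to\pm\infty$. Write $E^{\alpha\beta}$ for the matrix units.
\begin{itemize}
\item[\rm(a)] For $q=h^2$ put $W(h)\equiv\Psi_+\Psi_-'-\Psi_+'\Psi_-$. Then
\begin{equation} \label{eq:Wronskian}
 \lim_{N\to\infty}\frac{\Tr\exp\bigl(-\hbar^2H+h\,\phi^N_0(E^{11}-E^{22},0)\bigr)}{2\prod_{j=1}^{N-1}\bigl(1+\E^{-\hbar^2j(N-j)/4}\bigr)}=\frac{W(h)}{2\kappa} .
\end{equation}
\item[\rm(b)] For $q=2/(x-\nu)^2$ put $C_\pm(\nu)\equiv\lim_{x\to\nu\pm0}|x-\nu|\,\Psi_\pm(x)$. Then
\begin{equation} \label{eq:structure}
 \EE\bigl[\phi_1(E^{12},t)\,\phi_{-1}(E^{21},0)\bigr]=\frac{\kappa^2}{W(0)}\int\E^{\nu^2/2}\,C_+(\nu)\,C_-(\nu)\,\E^{\I\nu t}\,\dd\nu .
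\end{equation}
\end{itemize}}

The right-hand side of \eqref{eq:Wronskian} is the formula of \cite{LZ04}, normalisation included. The variable $x$ in \eqref{eq:LZ} turns out to be the magnon velocity. Since $W(h)$ vanishes when $-h^2$ is an eigenvalue of $-\partial^2+\kappa^2\E^{x^2/2}$, the field is not Gaussian.

For small $\kappa$ let $\varrho$ be the large solution of $\lambda(\varrho)=\varrho$, that is, of $\kappa=\varrho\,\E^{-\varrho^2/2r}$.

\statement{Theorem 3 (asymptotic freedom)}{Set $t=0$ and fix a traceless hermitian $X$. Let $\bm n$ be a uniform unit vector in $\mathbb C^r$, and let $g_1,g_2,\dots$ be independent standard complex Gaussians, independent of $\bm n$. As $\kappa\to0$ we have, jointly in law for all traceless $Y$ and all $m\geqslant1$,
\begin{equation}
 \frac{\phi_0(Y)}{2\varrho}\to\bra{\bm n}Y\ket{\bm n} , \qquad \phi_m(X)\to2\sqrt{\frac vm}\;g_m , \qquad v\equiv\bra{\bm n}X^2\ket{\bm n}-\bra{\bm n}X\ket{\bm n}^2 .
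\end{equation}}

So the zero mode lies on a copy of $\mathbb{CP}^{r-1}$ of diverging size, and the fluctuations are tangent to it, with the free propagator $1/|m|$. For $r=2$ the coupling $\varrho^{-2}$ has the two-loop running found in \cite{HoZ98,LZ13}.

The spin chain is our regularisation of the sigma model. We do not prove that a lattice of classical spins has the same limit. Nor do we take the infinite-volume limit $\kappa\to\infty$, or determine the large-$m$ asymptotics at fixed $\kappa$.
\medskip

The \textbf{outline} is as follows. Section~\ref{sec:GT} expresses all Fourier modes of the spin as sums over paths in an eigenbasis of the finite chain. Section~\ref{sec:limit} takes the limit and proves Theorem~1. Sections \ref{sec:ODE} and \ref{sec:AF} prove Theorems 2 and~3. Two general inequalities are derived in the appendices.

\section{Spin operators in the Gelfand--Tsetlin basis} \label{sec:GT}

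The eigenbasis that we use is known \cite{TU97,KKN97,NT98,JLM26}, and its cyclic symmetry is familiar from the affine Yangian \cite{Gua05}. We rederive it in a form that gives the matrix elements of all modes together with the positivity needed for estimates. The chain of rank-one perturbations below resembles the inverse spectral theory of the Szeg\H o and Benjamin--Ono equations \cite{GG12,GK21}. The classical equation associated with \eqref{eq:H} is that of half-wave maps \cite{ZS15,GL26}.

\subsection{Formalism: a hole in the chain}

Extend the colour labels at site $j$ to all integers by $\ket{k+r}_j\equiv\omega^j\ket k_j$, as for the evaluated wedges of \cite{LS22}. All modes are then among the operators $S^{kl}\equiv\sum_j\ket k\bra l_j$. Add one more colour $\circ$, the \emph{hole}, and let $\mathcal T\subset(\mathbb C^{r+1})^{\otimes N}$ be the space with exactly one hole. Let $z$ multiply by $\omega^j$ when the hole is at $j$. Then
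\begin{equation}
 a_k\equiv\sum_j\ket\circ\bra k_j\colon\mathcal H\to\mathcal T , \qquad S^{kl}=a_k^*\,a_l , \qquad a_{k+r}=z^{-1}a_k .
\end{equation}
The frozen Dunkl operator of the hole is the hermitian operator
\begin{equation}
 L_0\equiv-\frac12-\sum_{i\neq j}\frac{\omega^i}{\omega^i-\omega^j}\sum_{k=1}^r\ket\circ\bra k_i\;\ket k\bra\circ_j \qquad\text{on}\quad\mathcal T .
\end{equation}
Let $U$ be the unitary that sends each $\ket k_j$ to $\ket{k+1}_j$ and fixes $\ket\circ_j$. Then $Ua_kU^{-1}=a_{k+1}$. Conjugating $L_0$ by $U$ multiplies the term $k=1$ by $\omega^{j-i}$, which lowers the fraction in front of it by one. Hence $L_k\equiv U^kL_0\,U^{-k}$ obeys
\begin{equation} \label{eq:rankone}
 L_k+1=L_{k-1}+a_k\,a_k^* , \qquad L_{k+r}=z^{-1}L_k\,z .
\end{equation}
Write $\Pi_k(y)$ for the spectral projectors of $L_k$, and define operators on $\mathcal H$ by
\begin{equation} \label{eq:Fop}
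 F_k(u)\equiv1+a_k^*\,(L_{k-1}-u)^{-1}a_k , \qquad \zeta_k(y)\equiv a_k^*\,\Pi_k(y)\,a_{k+1} .
\end{equation}
They have period $r$ in $k$. By \eqref{eq:rankone} and the resolvent identity,
\begin{equation} \label{eq:Finv}
 F_k(u)^{-1}=1-a_k^*\,(L_k+1-u)^{-1}a_k .
\end{equation}

\textbf{Yangian relations.} We use two published results. First, the monodromy matrix of \cite{BG93}, which in our notation and up to a shift of $u$ is $t_{\alpha\beta}(u)=\delta_{\alpha\beta}+a_\alpha^*(u+L_0)^{-1}a_\beta$, commutes with $H$ and obeys
\begin{equation}
 (u-v)\,[t_{\alpha\beta}(u),t_{\gamma\delta}(v)]=t_{\gamma\beta}(u)\,t_{\alpha\delta}(v)-t_{\gamma\beta}(v)\,t_{\alpha\delta}(u) .
\end{equation}
Second, consider the Gauss decomposition of any such matrix \cite{BK05}. Its diagonal entries $D_\alpha(u)$ commute with each other. The series $e=t_{11}^{-1}t_{12}$ and $f=t_{21}t_{11}^{-1}$ commute with $D_\alpha$ for $\alpha>2$, and
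\begin{equation} \label{eq:Gauss}
 \begin{aligned}
 (u-v)\,[D_\alpha(u),e(v)]&=(-1)^\alpha\,D_\alpha(u)\,\bigl(e(u)-e(v)\bigr) , \qquad \alpha=1,2 , \\
 (u-v)\,[e(u),f(v)]&=D_2(u)/D_1(u)-D_2(v)/D_1(v) .
 \end{aligned}
\end{equation}
In our case the resolvent identity gives $D_\alpha(u)=F_\alpha(1-\alpha-u)$ and $e(u)=\sum_y\zeta_1(y)/(u+1+y)$, and likewise for $f$ with $\zeta_1^*$. Take residues in \eqref{eq:Gauss} and conjugate by powers of $U$. With Kronecker deltas mod $r$, the result is
\begin{align}
 F_l(u)\,\zeta_k(y)&=\Bigl(\frac{y+1-u}{y-u}\Bigr)^{\delta_{l,k}-\delta_{l,k+1}}\zeta_k(y)\,F_l(u) , \label{eq:Fzeta}\\
 \frac{F_{k+1}(u)}{F_k(u+1)}&=1-\sum_y\frac{[\zeta_k(y),\zeta_k(y)^*]}{y-u} . \label{eq:zz}
\end{align}

Now extend $H$ to $r+1$ colours. It commutes with $a_1,\dots,a_r$ and $L_0$, which come from the Yangian of that chain, and hence with $L_1,\dots,L_{r-1}$. A direct computation gives $[H,z]=(L_0+\tfrac12)\,z$ on $\mathcal T$. As $a_0^*=a_r^*\,z^{-1}$, we obtain
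\begin{equation} \label{eq:Hzeta}
 [H,\zeta_k(y)]=-\delta_{k,0}\,(y+\tfrac12)\,\zeta_k(y) .
\end{equation}

\subsection{Words and walls}

Divide $[-N/2,N/2]$ into $N$ \emph{cells} $[y,y+1]$, each named by its left end $y$. A \emph{word} $\sigma\in\{1,\dots,r\}^N$ colours the cells, and a \emph{run} is a maximal interval of one colour. Put
\begin{equation}
 F_\alpha^\sigma(u)\equiv\prod_{y\text{ of colour }\alpha}\frac{y+1-u}{y-u} ,
\end{equation}
and define $p_k^\pm(x;\sigma)\geqslant0$ by \eqref{eq:p}. Thus $p_k^+$ is nonzero exactly at the left ends of runs of colour $k+1$, and $p_k^-$ exactly at the right ends of runs of colour $k$.

A word has a \emph{lift} $k_1\leqslant\dots\leqslant k_N$, with $k_j=\sigma_j$ mod $r$ and all steps $k_{j+1}-k_j$ less than $r$. The lift is unique up to a common multiple of $r$. Its \emph{walls} are the points $-N/2+\#\{j:k_j\leqslant k\}$, of type $k$ mod $r$. The interior walls of type $0$ sit at the descents $\sigma_j>\sigma_{j+1}$ and form the motif.

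\statement{Proposition 4}{There is an orthonormal basis $\ket\sigma$ of $\mathcal H$ with
\begin{equation} \label{eq:energy}
 F_\alpha(u)\,\ket\sigma=F_\alpha^\sigma(u)\,\ket\sigma , \qquad H\,\ket\sigma=\frac12\sum_{j:\,\sigma_j>\sigma_{j+1}}j\,(N-j)\;\ket\sigma .
\end{equation}
The vector $\zeta_k(y)\ket\sigma$ vanishes unless $y$ is the first cell of a run of colour $k+1$. In that case it is a multiple of $\ket{\sigma'}$, where $\sigma'$ has this cell recoloured to $k$, and its squared norm is $p_k^+(y;\sigma)\,p_k^-(y+1;\sigma')$.}

To prove this, let $w$ be a unit joint eigenvector with eigenvalues $F^\sigma_\alpha$. By \eqref{eq:Fop}--\eqref{eq:Finv},
\begin{equation} \label{eq:norms}
 \|\Pi_k(y)\,a_{k+1}\,w\|^2=p_k^+(y;\sigma) , \qquad \|\Pi_k(y)\,a_k\,w\|^2=p_k^-(y+1;\sigma) .
\end{equation}
So $\zeta_k(y)\,w$ can be nonzero only if $y$ begins a run of colour $k+1$, and $\zeta_k(y)^*w$ only if $y$ ends a run of colour $k$. These cases exclude each other. In the first case \eqref{eq:Fzeta} shows that $\zeta_k(y)\,w$ has eigenvalues $F_\alpha^{\sigma'}$, and the residue of \eqref{eq:zz} gives
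\begin{equation}
 \|\zeta_k(y)\,w\|^2=\frac{p_k^+(y;\sigma)}{F_k^\sigma(y+1)}=p_k^+(y;\sigma)\,p_k^-(y+1;\sigma') .
\end{equation}
The second case gives the same value for the reverse move.

This value is nonzero precisely when lowering one entry of the lift by one keeps all steps in $\{0,\dots,r-1\}$. Such moves connect all words. Indeed, repeatedly lowering the first entry of the last run leads to a constant word, and lowering $k_1,\dots,k_N$ in turn connects the constant words. The vector $\ket{1\cdots1}$ has the eigenvalues of the word $(1,\dots,1)$, because $\sum_{j(\neq i)}\omega^i/(\omega^i-\omega^j)=(N-1)/2$. We therefore get eigenvectors for all $r^N$ words. Their eigenvalues are distinct, so they form an orthogonal basis. Finally, a move shifts one wall of type $k$ from $y$ to $y+1$, so the energies follow from \eqref{eq:Hzeta}.

Expanding $F_\alpha$ at infinity shows that $S^{\alpha\alpha}$ counts the cells of colour $\alpha$.

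\subsection{Fourier modes as sums over paths}

Fix $k<l$ and put $n=l-k$. A \emph{path} from $\sigma^{(l)}\equiv\sigma$ is a sequence of cells $\gamma=(y_{l-1},\dots,y_k)$ such that $y_j$ has colour $j+1$ in $\sigma^{(j+1)}$. Here $\sigma^{(j)}$ is obtained from $\sigma^{(j+1)}$ by recolouring $y_j$ to $j$.

\statement{Proposition 5}{We have $S^{kl}\ket\sigma=\sum_\gamma A(\gamma)\,\ket{\sigma^{(k)}}$, where the term $\gamma$ is $a_k^*\,\Pi_k(y_k)\cdots\Pi_{l-1}(y_{l-1})\,a_l\ket\sigma$ and
\begin{equation} \label{eq:A}
 |A(\gamma)|^2=p^+_{l-1}(y_{l-1};\sigma)\ \prod_{j=k+1}^{l-1}T_j(y_j,y_{j-1})\ \ p_k^-(y_k+1;\sigma^{(k)}) .
\end{equation}
Here $T_j$ is a stochastic matrix, depending on $\sigma^{(j)}$, that obeys
\begin{equation} \label{eq:T}
 (y+1-y')^2\;T_j(y,y')=p_j^-(y+1;\sigma^{(j)})\;p^+_{j-1}(y';\sigma^{(j)}) .
\end{equation}
If $A(\gamma)\neq0$ then $\sigma^{(k)}$ arises from $\sigma$ by $n$ unit shifts of walls to the right. At most $n!$ such paths end at a given word.}

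For the proof, apply Proposition~4 to $r+1$ colours in the order $(\circ,1,2,\dots,r)$. This gives a basis $\mathcal B_0$ of $\mathcal T$, labelled by words with one hole. The operator $F_\circ$ of this chain equals $1+(L_0-u)^{-1}$ on $\mathcal T$, so $L_0$ measures the cell of the hole. On $\mathcal H$ the other $F$s reduce to \eqref{eq:Fop}. Put $\mathcal B_j\equiv U^j\mathcal B_0$, with colours relabelled accordingly. On $\mathcal B_j$ the cell of the hole is measured by $L_j$.

The operator $U$ is the exchange $\circ\leftrightarrow1$ followed by the cyclic symmetry of the chain with order $(1,\circ,2,\dots,r)$. Hence $\mathcal B_1$ is the basis of Proposition~4 for that order. The operators $F_2,\dots,F_r$ are the same for both orders, and they commute with $a_1$ by \eqref{eq:Fzeta}. Decompose $\mathcal T$ into their joint eigenspaces and conjugate by $U^{j-1}$. For each $j$ this gives a decomposition $\mathcal T=\bigoplus_\tau\mathcal T_j^\tau$ over words $\tau$ without hole, with two properties:
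\begin{itemize}
\item in both $\mathcal B_{j-1}$ and $\mathcal B_j$, the space $\mathcal T_j^\tau$ is spanned by the words obtained from $\tau$ by replacing one letter $j$ by the hole;
\item $a_j\ket\tau\in\mathcal T_j^\tau$, so on this space $a_ja_j^*=a_j\ket\tau\bra\tau a_j^*$.
\end{itemize}
Let $T_j$ consist of the squared moduli of the unitary matrix relating the two bases of $\mathcal T_j^\tau$. Then \eqref{eq:T} follows from \eqref{eq:rankone} and \eqref{eq:norms}. Expanding $a_l\ket\sigma$ successively in $\mathcal B_{l-1},\dots,\mathcal B_k$ and applying $a_k^*$ gives \eqref{eq:A}.

For the last two claims, lower the entries of the lift along a path with $A(\gamma)\neq0$. After each move all steps lie in $\{0,\dots,r-1\}$, except that the step to the right of the current cell may equal $r$. Indeed, if that step equals $r$ then $p^-_j=0$, and \eqref{eq:T} forces the next cell to be $y_j+1$. Otherwise the next cell begins a run. At the end $p_k^-\neq0$, so all steps are less than $r$. The final sequence is thus the lift of $\sigma^{(k)}$ whose sum is $n$ less than the initial sum. It determines the cells of $\gamma$ up to order. This proves the proposition.

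When no denominator vanishes, \eqref{eq:rankone} also gives the operator identity
\begin{equation} \label{eq:zetaprod}
 a_k^*\,\Pi_k(y_k)\cdots\Pi_{l-1}(y_{l-1})\,a_l=\frac{\zeta_k(y_k)\cdots\zeta_{l-1}(y_{l-1})}{\prod_{j=k+1}^{l-1}(y_j-y_{j-1}+1)} ,
\end{equation}
which is the quantum version of \eqref{eq:Phi}.

\section{The scaling limit} \label{sec:limit}

From now on we multiply the positions, the weights $p^\pm$ and the amplitudes $A$ by $\hbar$, and leave $T_j$ unchanged. A word becomes a step function $\sigma$ on $[-R,R]$ with cells of length $\hbar$. Constants $C$ and $c>0$ do not depend on $N$, which we take large.

\subsection{The Gibbs measure on words} \label{sec:Gibbs}

Put $c_j\equiv\E^{-\hbar^2j(N-j)/2r}$. By \eqref{eq:scaling} this equals $\hbar\,\lambda(\hbar j-R)$. In terms of the steps $s_j$ of the lift, the Boltzmann weight of \eqref{eq:energy} is
\begin{equation} \label{eq:weight}
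 \prod_{j:\,\sigma_j>\sigma_{j+1}}c_j^{\,r}=\prod_{j=1}^{N-1}c_j^{\,s_j}\ \prod_{j=1}^N\Bigl(\frac{c_j}{c_{j-1}}\Bigr)^{\sigma_j}=\E^{V}\prod_{j=1}^{N-1}c_j^{\,s_j} ,
\end{equation}
where $V$ is the integral \eqref{eq:V} over $[-R,R]$. So the Gibbs measure is the reweighting by $\E^V$ of a reference law $\EE_0^N$. Under this law $\sigma_1$ is uniform and the steps $s_j\in\{0,\dots,r-1\}$ are independent, with weights $c_j^{\,s_j}$. On compact intervals a step equals one with probability $\hbar\lambda+O(\hbar^2)$ and exceeds one with probability $O(\hbar^2)$. There $\EE_0^N$ therefore converges to $\EE_0$.

Far away the colour oscillates rapidly. We show in Appendix~\ref{app:subG} that for real $g$ with $\sum_\alpha g(x,\alpha)=0$,
\begin{equation} \label{eq:subG}
 \EE_0^N\exp\int g(x,\sigma(x))\,\dd x\ \leqslant\ \exp\Bigl(C_r\int\frac{\max_\alpha g(x,\alpha)^2}{\lambda(x)}\,\dd x\Bigr) ,
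\end{equation}
where $C_r$ depends only on $r$. By Fatou's lemma this also holds for $\EE_0$. Conditioning on the colour at one point costs at most a factor $r$. We apply \eqref{eq:subG} to $V$, to $\Phi^{\alpha\alpha}$, and to the last term of
\begin{equation} \label{eq:logF}
 \log F_\alpha^\sigma(u)=\frac1r\int_{-R}^R\frac{\dd x}{x-u}+\int_{-R}^R\frac{1_{\sigma(x)=\alpha}-1/r}{x-u}\,\dd x .
\end{equation}
In each case the region $|x|>M$ contributes little in $L^2$ when $M$ is large, uniformly in $N$. For \eqref{eq:logF} this holds uniformly on compact sets of $u$, by Cauchy's formula. Moreover, $\E^V$ is bounded in every $L^q$, and its mean is at least one.

It follows that \eqref{eq:V}--\eqref{eq:p} are well defined and that the Gibbs measure converges to $\EE$. By Skorokhod's theorem we may assume that, almost surely, the following all converge: the walls in each compact interval, the $\Phi^{\alpha\alpha}$, and, for each integer $M$, the factor of $F^\sigma_\alpha$ coming from $|x|>M$, locally uniformly on $|u|<M$. Then the weights $p^\pm$ of each wall converge. They have the same limits after a bounded number of shifts by $\hbar$ of walls in a compact interval.

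\subsection{Bounds on paths} \label{sec:paths}

Write $[x]\equiv1+|x|$ and $\eta(x)\equiv[x]^{-28}$. Define
\begin{equation} \label{eq:K}
 K\equiv1+\sum_{\alpha,\pm}\int_{|x|\leqslant R+1}\bigl|F_\alpha^\sigma\bigl(x+\I\eta(x)\bigr)\bigr|^{\pm4}\,\frac{\eta(x)^2}{[x]^4}\,\dd x ,
\end{equation}
with $R=\infty$ in the limit. The first term of \eqref{eq:logF} contributes at most a factor $C([x]/\eta)^{1/2}$ to $|F_\alpha^\sigma|^{\pm1}$. For the second term the exponent in \eqref{eq:subG} is bounded uniformly in $x$, as $\lambda$ grows faster than any power. By Minkowski's inequality all moments of $K$ are bounded uniformly in $N$.

The functions $F^\sigma_{k+1}$ and $-1/F^\sigma_k$ have nonnegative imaginary part in the upper half-plane. It is at least $\sum_yp(y)\operatorname{Im}u/|y-u|^2$, with $p=p_k^+$ and $p=p_k^-$ respectively. Restricting the integral in \eqref{eq:K} to $|x-y|\leqslant\eta(y)$ gives $K\geqslant c\,p(y)^4[y]^{24}$. Restricting it to $|x|\leqslant1$ controls the sum of the weights. Thus
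\begin{equation} \label{eq:tame}
 p(y)\leqslant CK\,[y]^{-6} , \qquad \sum_yp(y)\,[y]^{-2}\leqslant CK .
\end{equation}
Recolouring a cell changes $|F_\alpha^\sigma|$ on the contour by at most a factor $1+\hbar/\eta\leqslant2$. Hence \eqref{eq:tame} holds along all paths of length $n$ from $\sigma$, with $K=K(\sigma)$ and $C$ depending on $n$.

Split the following sum at $|y'|=|y|/2$. For large $y'$ use that $T_j$ is stochastic, and for small $y'$ use \eqref{eq:T} and \eqref{eq:tame}. For $0\leqslant a\leqslant6$ we find
\begin{equation} \label{eq:onestep}
 \sum_{y'}T_j(y,y')\,[y']^{-a}\leqslant C\,[y]^{-a}+CK\,[y]^{-6}\sum_{y'}p^+_{j-1}(y')\,[y']^{-2}\leqslant CK^2\,[y]^{-a} .
\end{equation}
Now insert a factor $[y_i]^4$ in \eqref{eq:A} and sum over $y_k,y_{k+1},\dots$ in turn. Use \eqref{eq:onestep} with $a=6$ until $y_i$ is reached, and with $a=2$ afterwards. This gives the key estimate
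\begin{equation} \label{eq:key}
 \sum_\gamma|A(\gamma)|^2\,\max_j\,[y_j]^4\leqslant C\,K^{2n} .
\end{equation}

The same estimate holds for the terms of \eqref{eq:Phi}. Their squared moduli have the form \eqref{eq:A} with $T_j(y,y')=p_j^-(y)\,p_{j-1}^+(y')/(y-y')^2$. This matrix is substochastic, since the Herglotz representation gives $1/p_j^-(y)=F_j'(y)\geqslant\sum_{y'}p_{j-1}^+(y')/(y-y')^2$.

Each monomial in the $\E^{\I\theta_x}$ occurs at most $(nq)!$ times in the $q$th power of a sum over paths. For any set $\Gamma$ of paths the average over the angles therefore obeys
\begin{equation} \label{eq:angles}
 \EE_\theta\Bigl|\sum_{\gamma\in\Gamma}A(\gamma)\Bigr|^{2q}\leqslant(nq)!\,\Bigl(\sum_{\gamma\in\Gamma}|A(\gamma)|^2\Bigr)^{q} .
\end{equation}
So \eqref{eq:Phi} converges in every $L^q$. Thanks to the factor $[y_j]^4$ in \eqref{eq:key}, its termwise time derivative does too.

\subsection{Correlation functions} \label{sec:corr}

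\textbf{A priori bounds.} Appendix~\ref{app:Holder} provides seminorms $\|\cdot\|_q$, $2\leqslant q\leqslant\infty$, that are invariant under adjoints and time evolution. The seminorm $\|\cdot\|_\infty$ is bounded by the operator norm, and
\begin{equation} \label{eq:Holder}
 \|Y\|_q^q\leqslant C\,\bigl\langle(Y^*Y)^{q/2}\bigr\rangle , \qquad |\langle Y_1\cdots Y_n\rangle|\leqslant C\prod_i\|Y_i\|_{q_i} \quad\text{if}\quad\sum_i\frac1{q_i}\leqslant1 .
\end{equation}
The second inequality requires that each $Y_i$ changes $\hbar^2H$ by at most $1/n$. This holds for all operators below, because shifting a wall by one cell changes $\hbar^2H$ by at most $\hbar R\to0$.

As in \cite{Tot93}, $\E^{-\hbar^2H}$ is a nonnegative combination of permutations. For $X=E^{11}-E^{22}$ all traces $\operatorname{tr}X^n$ are nonnegative, and hence so are all $\langle X_{j_1}\cdots X_{j_{2q}}\rangle$. For real $|f_j|\leqslant1$ this implies
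\begin{equation} \label{eq:domination}
 \Bigl\langle\Bigl(\hbar\sum_jf_jX_j\Bigr)^{2q}\Bigr\rangle\leqslant\bigl\langle\phi_0^N(X,0)^{2q}\bigr\rangle .
\end{equation}
By \eqref{eq:subG} the right-hand side is a moment of a variable that is sub-Gaussian uniformly in $N$. The unitary conjugates of $X$ span $\mathfrak{sl}_r$, so all $\|\phi^N_m(X,t)\|_q$ with $q<\infty$ are bounded uniformly in $N$ and $m$.
\medskip

\textbf{Truncation.} Let $\Phi_N$ be one of the operators $\hbar\,\E^{\I\hbar tH}(S^{kl}-\delta_{kl}N/r)\,\E^{-\I\hbar tH}$, with an ordinary Kronecker delta, and let $\Phi=\Phi^{kl}(t)$. Choose $M$ and a cut-off $0\leqslant\chi(\sigma)\leqslant1$. We take $\chi$ to be a continuous, compactly supported function of the $\log|F_\alpha^\sigma(\I)|$, the $\Phi^{\alpha\alpha}$, and the number of walls in $[-M-1,M+1]$.

For $k<l$ define $\Psi_N\ket\sigma$ by keeping the paths inside $[-M,M]$ and multiplying by $\chi(\sigma)$. For $k=l$ just multiply by $\chi$, and for $k>l$ take adjoints. Define $\Psi$ from $\Phi$ in the same way. The matrix $\Psi_N$ has boundedly many nonzero entries in each row and column, all bounded, so its operator norm is bounded uniformly in $N$. The random variable $\Psi$ is bounded too. For $k<l$, Proposition~5 and \eqref{eq:key} give
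\begin{equation} \label{eq:trunc}
 \bigl\|(\Phi_N-\Psi_N)\ket\sigma\bigr\|^2\leqslant C\,K^{2(l-k)}\,\bigl(M^{-4}+(1-\chi)^2\bigr) .
\end{equation}
By taking $M$ large and then $\chi$ close to one, we can thus make both $\limsup_N\|\Phi_N-\Psi_N\|_2$ and $\EE|\Phi-\Psi|^2$ as small as we like. The case $k=l$ is immediate, and $k>l$ follows by taking adjoints.

Now replace the factors of a product $\Phi_N^{(1)}\cdots\Phi_N^{(n)}$ one at a time. By \eqref{eq:Holder} the $i$th replacement changes the thermal average by at most
\begin{equation}
 C\,\prod_{j<i}\|\Psi_N^{(j)}\|_\infty\ \|\Phi^{(i)}_N-\Psi^{(i)}_N\|_2\ \prod_{j>i}\|\Phi_N^{(j)}\|_{2n} .
\end{equation}
This is arbitrarily small if the $i$th truncation is chosen after the earlier ones. The same argument applies in the limit. It therefore suffices to prove \eqref{eq:main} for truncated operators.
\medskip

\textbf{Finitely many walls.} Use the almost sure convergence of \S\ref{sec:Gibbs}. A product of truncated operators moves only finitely many walls, each by boundedly many cells. For large $N$ these walls are far apart compared to $\hbar$, so \eqref{eq:zetaprod} applies.

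Label the words that occur by the vector $\mu$ of displacements of the walls. Let $A_i(\mu)\neq0$ be the matrix element of $\hbar\,\zeta$ that takes $\mu$ to $\mu+\varepsilon_i$. The commutator $[S^{k,k+1},S^{l+1,l}]$ is zero or diagonal. Its matrix element from $\mu+\varepsilon_j$ to $\mu+\varepsilon_i$ gives, for $i\neq j$,
\begin{equation}
 A_i(\mu)\,\overline{A_j(\mu)}=\overline{A_j(\mu+\varepsilon_i)}\,A_i(\mu+\varepsilon_j) .
\end{equation}
So the phase around every elementary square is trivial, and we can choose the phases of these basis vectors to make all $A_i(\mu)$ positive. By Proposition~4 and \S\ref{sec:Gibbs} we then have $A_i(\mu)\to\sqrt{p^+p^-}$, independently of $\mu$. By \eqref{eq:Hzeta}, time evolution supplies the factor $\E^{-\I xt}$ for a wall $x$ of type $0$.

Each $\Psi_N$ thus tends to the Laurent polynomial $\Psi$, with the $\E^{\I\theta_x}$ replaced by commuting shifts of $\mu$. The diagonal matrix element of the product tends to the constant term, which is the average over the angles. Bounded convergence now gives \eqref{eq:main}. The sub-Gaussian bound follows from \eqref{eq:domination}, and the symmetries are inherited from the chain. This proves Theorem~1.

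The argument also allows time derivatives among the factors, provided their seminorms $\|\cdot\|_q$ are bounded in $N$. One only has to replace $M^{-4}$ by $M^{-2}$ in \eqref{eq:trunc}.

\section{Connection to differential equations} \label{sec:ODE}

Let $h_\alpha(x)$ be fields with $\sum_\alpha h_\alpha=0$, smooth and bounded on the half-lines considered. Put $g(x,\alpha)=x\,(\alpha-\bar\alpha)/r+h_\alpha(x)$ and
\begin{equation}
 f_\alpha^\pm(x)\equiv\EE_0\Bigl[\exp\int_{\pm(y-x)>0}g(y,\sigma(y))\,\dd y\ \Big|\ \sigma(x)=\alpha\Bigr] .
\end{equation}
By \eqref{eq:subG}, $f^\pm_\alpha\to1$ as $x\to\pm\infty$. The Markov property gives
\[
 \mp\partial f_\alpha^\pm=\lambda\,(f^\pm_{\alpha\pm1}-f^\pm_\alpha)+g(x,\alpha)\,f^\pm_\alpha .
\]
Since $\lambda'/\lambda=x/r$, the functions $\psi_\alpha^\pm\equiv\E^{\mp\Lambda}\lambda^{\pm(\alpha-\bar\alpha)}f_\alpha^\pm$ obey
\begin{equation} \label{eq:system}
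 (\mp\partial-h_\alpha)\,\psi^\pm_\alpha=\psi^\pm_{\alpha\pm1} , \qquad \psi^+_{r+1}\equiv\lambda^r\,\psi_1^+ , \quad \psi_0^-\equiv\lambda^r\,\psi_r^- .
\end{equation}
For constant fields this is the equation $\prod_\alpha(-\partial-h_\alpha)\,\psi_1^+=\kappa^r\,\E^{x^2/2}\,\psi_1^+$ of order $r$.

Now take $r=2$ and $h_1=-h_2=h(x)$. Then $\Psi_+=\sqrt\kappa\,\psi_1^+$ and $\Psi_-=\sqrt\kappa\,\psi_2^-$ solve \eqref{eq:LZ} with $q=h^2-h'$, and they have the asymptotics stated in Theorem~2.
\medskip

\textbf{Partition function.} Let $h$ be constant. By \eqref{eq:weight} the ratio in \eqref{eq:Wronskian} equals $\EE_0^N\exp\int g$. By \S\ref{sec:Gibbs} it converges to
\begin{equation}
 \frac12\sum_\alpha f_\alpha^+f_\alpha^-=\frac1{2\kappa}\Bigl(\Psi_+\,(\partial+h)\Psi_-+\Psi_-\,(-\partial-h)\Psi_+\Bigr)=\frac{W(h)}{2\kappa} .
\end{equation}

\textbf{Structure factor.} We have $\phi_{-1}(E^{21},t)=\Phi^{01}(t)=\sum_{\nu\in\mathcal X_0}\zeta(\nu,t)$. As $F_1F_2=-1$, the weights $p_0^+$ and $p_0^-$ coincide. The left-hand side of \eqref{eq:structure} is therefore $\EE\sum_{\nu\in\mathcal X_0}p_0^+(\nu)^2\,\E^{\I\nu t}$.

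If there is no other wall within distance $\delta$ of $\nu$, then \eqref{eq:logF} gives
\begin{equation}
 p_0^+(\nu)^2=\delta^2\exp\int_{|y-\nu|>\delta}\frac{1_{\sigma(y)=1}-1_{\sigma(y)=2}}{y-\nu}\,\dd y .
\end{equation}
This corresponds to $h(y)=1/(y-\nu)$, for which $q=2/(y-\nu)^2$. Under $\EE_0$ the walls of type $0$ have intensity $\lambda/2$, and the two sides of a wall are independent. Restrict to the event that no other wall is within $\delta$, and let $\delta\to0$ by monotone convergence. The spectral density is
\begin{equation}
 \frac{2\kappa}{W(0)}\,\frac{\lambda(\nu)}2\,\lim_{\delta\to0}\delta^2f_1^+(\nu+\delta)\,f_2^-(\nu-\delta)=\frac{\lambda(\nu)^2\,C_+(\nu)\,C_-(\nu)}{W(0)} .
\end{equation}
This proves Theorem~2.

\section{Asymptotic freedom} \label{sec:AF}

We now let $\kappa\to0$, with constants uniform in $\kappa$. The plan is to compare the field with its time derivative, and then to show that the latter becomes Gaussian.

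\subsection{The gap in the motif}

Set $h=0$. For $x\geqslant\varrho-M/\varrho$ we have $\int_x^\infty y^2\,\dd y/\lambda(y)\leqslant C_M$. By \eqref{eq:subG} and Jensen's inequality, $f_\alpha^+(x)$ is then bounded above and away from zero. Given $\sigma(x)$, the law of $\sigma$ to the right of $x$ has a density with respect to $\EE_0$ that is bounded in $L^2$. The left side is treated using the symmetry $(x,\alpha)\mapsto(-x,r+1-\alpha)$.

Let $x_-<0<x_+$ be the walls of type $0$ closest to the origin. Between them lie $r-1$ \emph{inner} walls $b_1<\dots<b_{r-1}$. Since $V=\int(\sigma-\bar\alpha)\,\dd\log\lambda$, the weight $\E^V$ cancels the Poisson intensity of each inner wall. The joint density of these $r+1$ walls is therefore proportional to $w(x_+)\,w(-x_-)$, where
\begin{equation}
 w(x)\equiv\lambda^r\psi_1^+=\lambda^{(r+1)/2}\,\E^{-\Lambda}f_1^+=\lambda(x)^r\int_x^\infty\frac{(y-x)^{r-1}}{(r-1)!}\,w(y)\,\dd y .
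\end{equation}
The last equality follows from \eqref{eq:system}.

Write $x=\varrho+s/\varrho$, so that $\log(\lambda/\varrho)=s/r+s^2/(2r\varrho^2)$. For $s\geqslant0$ the expression with $\E^{-\Lambda}$ shows that $w(x)\leqslant C\,\E^{-s}w(\varrho)$, and that $w(x)\geqslant c\,w(\varrho)$ if $s\leqslant1$. For $0\leqslant x\leqslant\varrho$ we have $\lambda^r\leqslant\varrho^r\E^{-|s|/2}$, and the integral expression then gives
\[
 w(x)\leqslant C\varrho\;\E^{-|s|/2}\,[s]^{r-1}\int_0^\infty w .
\]
Integrating out the inner walls only adds a factor proportional to $(x_+-x_-)^{r-1}$. Hence $\varrho\,(|x_\pm|-\varrho)$ is tight, and given $x_\pm$ the inner walls are uniformly distributed.

The region $|x|>\varrho$ contributes $O(1/\varrho)$ to $\Phi^{\alpha\alpha}$ in every $L^q$. So the vector with entries $\Phi^{\alpha\alpha}/2\varrho+1/r$ is bounded in $L^q$ and converges to the uniform law on the simplex. That is the law of $(|n_\alpha|^2)_\alpha$. By $\mathit{SU}(r)$ invariance the diagonal determines the characteristic function of $\phi_0$, so $\phi_0/2\varrho\to\bra{\bm n}\cdot\ket{\bm n}$. By \eqref{eq:domination}, all $\phi_m/\varrho$ are bounded in every $L^q$.

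\subsection{Left and right movers}

Condition on $b_0\equiv x_-$, the inner walls, and $b_r\equiv x_+$. Up to an event whose probability is small for large $M$, we may assume that $\varrho\,\bigl||x_\pm|-\varrho\bigr|\leqslant M$ and $b_\alpha-b_{\alpha-1}\geqslant\varrho/M$. In this subsection $O$ and $o$ are meant in probability. We have
\begin{equation}
 F_\alpha(u)=\frac{b_\alpha-u}{b_{\alpha-1}-u}\,\Bigl(\frac{u-x_-}{x_+-u}\Bigr)^{1/r}\exp\int_{x\notin[x_-,x_+]}\frac{1_{\sigma(x)=\alpha}-1/r}{x-u}\,\dd x .
\end{equation}
In particular, the inner walls have $|\zeta|^2=O(\varrho^2)$.

For the walls $x\geqslant x_+$ use the variable $s=\varrho\,(u-x_+)$. Divide $F_\alpha$ by $\varrho^{2/r}$ for $\alpha\neq r$, and by $\varrho^{2/r-2}$ for $\alpha=r$. On the contour $s+\I\eta(s)$, $s\geqslant-1$, the normalised prefactor and its inverse are at most $C[s]$. The exponential has bounded moments by \eqref{eq:subG}, since the intensity of walls in $s$ is at least $c\,\E^{s/r}$. So \S\ref{sec:paths} applies in the variable $s$.

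Undoing the normalisation, the paths $(x_k,\dots,x_{l-1})$ that stay on the right obey
\begin{equation} \label{eq:segment}
 \sum|A|^2\,\max_j\,[s_j]^4=\begin{cases}O(1)&\text{if $k=0$ and $l\neq0$ mod $r$},\\ O(\varrho^{-2})&\text{otherwise}.\end{cases}
\end{equation}
For paths that stay on the left, the first case is instead $l=1$ and $k\neq1$ mod $r$. We call the first case \emph{dominant}.

Cut a general path into single inner walls and maximal one-sided segments. Consecutive pieces are at distance at least $c\varrho$. Each cut thus costs a factor $O(\varrho^{-2})$ in $|A|^2$, while each inner wall gives $O(\varrho^2)$. The paths with $S$ segments therefore have total weight $O(\varrho^{2-2S})$.

A path contributing to $\phi_m$, $m\geqslant1$, contains exactly $m$ walls of type $0$, so $S\geqslant1$. By \eqref{eq:angles} only paths with a single, dominant segment survive. Let $\phi_m^+$ and $\phi_m^-$ be the contributions for which this segment lies on the right and on the left. Both are $O(1)$. The frequency of a path is the sum of its walls of type $0$, and its deviation from $\pm m\varrho$ is controlled by the factor $[s_j]^4$ in \eqref{eq:segment}. Hence
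\begin{equation} \label{eq:movers}
 \phi_m=\phi_m^++\phi_m^-+o(1) , \qquad \frac{\dot\phi_m}{\I m\varrho}=\phi_m^+-\phi_m^-+o(1) .
\end{equation}

Now add $\pi$ to the angles of all walls $x\leqslant x_-$ of types $0$ and $1$. This preserves the measure. A dominant left segment has one more wall of type $0$ than of type $1$, so all $\phi_m^-$ change sign. The $\phi_m^+$ are unchanged, and $\phi_0$ changes by $O(1)$. It therefore suffices to prove Theorem~3 with $\dot\phi_m/(\I m\varrho)$ in place of $\phi_m$. We also see that $\phi_m/\varrho\to0$ in every $L^q$ for $m\neq0$.

\subsection{Integration by parts}

Return for a moment to finite $N$ at fixed $\kappa$. Let $f(\vartheta)=\sum_{m\neq0}f_m\,\E^{\I m\vartheta}$ be a real trigonometric polynomial. Put
\begin{equation}
 \phi(f)\equiv\sum_mf_m\,\phi^N_m(X,0) , \qquad \delta Y\equiv\frac\I\hbar\,[\phi(f),Y] , \qquad J\equiv\dot\phi(f)=-\delta(\hbar^2H) .
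\end{equation}
Cyclicity of the trace gives
\begin{equation} \label{eq:KMS}
 \langle\delta Y\rangle=-\langle Y\widetilde J\,\rangle , \qquad \widetilde J\equiv\int_0^1\E^{-s\hbar^2H}J\,\E^{s\hbar^2H}\,\dd s .
\end{equation}
Since $J$ changes $\hbar^2H$ by $O(\hbar R)$, Bernstein's inequality (Appendix~\ref{app:Holder}) gives $\|\widetilde J-J\|_q\leqslant C\hbar R\,\|J\|_q$. With $\vartheta_j=2\pi j/N$ we further compute
\begin{equation}
 -\delta J=\hbar^2\sum_{i<j}\frac{\bigl(f(\vartheta_i)-f(\vartheta_j)\bigr)^2}{|\E^{\I\vartheta_i}-\E^{\I\vartheta_j}|^2}\,(X_i-X_j)^2P_{ij} .
\end{equation}
The fraction is a trigonometric polynomial in $\vartheta_i$ and $\vartheta_j$, with mean $\sum_m|m|\,|f_m|^2$. The operator $(X_i-X_j)^2P_{ij}$ has vanishing partial traces, so it lies in $\mathfrak{sl}_r\otimes\mathfrak{sl}_r$. Thus $-\delta J$ equals a fixed quadratic polynomial $Q$ in finitely many modes, up to terms with $i=j$ of total norm $O(\hbar R)$.

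Taking $Y=J^{2q-1}$ in \eqref{eq:KMS} and using \eqref{eq:Holder}, we find $\|J\|_{2q}^2\leqslant C_q\|\delta J\|_q$, which is bounded in $N$. By the last remark of \S\ref{sec:corr} we may let $N\to\infty$ in \eqref{eq:KMS}. For any polynomial $P$ in $\phi_0/\varrho$ this yields
\begin{equation} \label{eq:Stein}
 \EE\bigl[P\,(J/\varrho)^{n+1}\bigr]=n\,\EE\bigl[P\,(J/\varrho)^{n-1}\,Q/\varrho^2\bigr]-\varrho^{-1}\,\EE\bigl[\delta P\,(J/\varrho)^n\bigr] .
\end{equation}
Here $\delta P$ is a fixed polynomial in finitely many $\phi_m/\varrho$.

Finally let $\kappa\to0$. The case $P=1$ and H\"older's inequality show that all moments of $J/\varrho$ stay bounded. So the last term of \eqref{eq:Stein} tends to zero. In $Q/\varrho^2$ only the zero mode survives. The expectation of $(X_1-X_2)^2P_{12}$ in the state $\bm n\otimes\bm n$ is $2v$, so
\begin{equation}
 Q/\varrho^2\to4v\sum_m|m|\,|f_m|^2 .
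\end{equation}
In the limit \eqref{eq:Stein} is thus the moment recursion of a variable that, given $\bm n$, is a centred Gaussian with this variance. As $v$ is bounded, the moments determine the law. Since $f$ is arbitrary, the $\dot\phi_m(X)/\varrho$ with $m\geqslant1$ become conditionally independent complex Gaussians of variance $4vm$. Together with \eqref{eq:movers} and the change of angles following it, this proves Theorem~3.

\appendix

\section{Exponential moments} \label{app:subG}

We prove \eqref{eq:subG} by the operator method of Le\'on and Perron \cite{LP04}. Equip the colours with the uniform probability measure, and let $\Pi$ project onto the constants. The transition operator $\mathsf P_j$ of $\EE_0^N$ is a convolution. Its nontrivial eigenvalues are $(1-c_j)/(1-c_j\,\E^{2\pi\I a/r})$, $0<a<r$. Their modulus is at most $1-\delta_j$, where $\delta_j\equiv c_j\sin^2(\pi/r)$. Hence $\mathsf P_j=\mathsf Q_j\mathsf B_j\mathsf Q_j$ with $\|\mathsf B_j\|\leqslant1$ and $\mathsf Q_j\equiv\Pi+\sqrt{1-\delta_j}\,(1-\Pi)$.

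Let $g_j(\alpha)$ be the integral of $g(\cdot,\alpha)$ over the $j$th cell. The left-hand side of \eqref{eq:subG} is at most
\begin{equation}
 \prod_{j=1}^N\|\E^{g_j/2}\,\mathsf Q_{j-1}\|\;\|\E^{g_j/2}\,\mathsf Q_j\| .
\end{equation}
Drop the indices and put $\epsilon=\max|g|$. We claim that $\|\E^{g/2}\mathsf Q\|^2\leqslant\E^{9\epsilon^2/\delta}$. If $\epsilon\geqslant\delta/4$ the trivial bound $\E^\epsilon$ suffices. Otherwise, write a real unit vector as $a+w$, with $a$ constant and $w$ of mean zero. Since $g$ has mean zero,
\begin{equation}
 \|\E^{g/2}\mathsf Q\,(a+w)\|^2\leqslant a^2(1+\epsilon^2)+4\epsilon\,\|w\|+(1-\delta/2)\,\|w\|^2\leqslant1+9\epsilon^2/\delta .
\end{equation}
Finally, $\max|g_j|^2\leqslant\hbar\int\max_\alpha g^2$ over the cell, and $c_{j-1},c_j\geqslant\hbar\lambda(x)/2$ on the cell once $\hbar R\leqslant1$. This gives \eqref{eq:subG}.

\section{A H\"older inequality for the Gibbs state} \label{app:Holder}

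For $a\in\mathbb Z$ let $\mathsf E_a$ be the spectral projector of $\hbar^2H$ for $[a-1,a+2)$. Define
\begin{equation}
 \|Y\|_q^q\equiv\frac{\sum_a\E^{-a}\Tr|\mathsf E_aY\mathsf E_a|^q}{\Tr\E^{-\hbar^2H}} , \qquad \|Y\|_\infty\equiv\sup_a\|\mathsf E_aY\mathsf E_a\| .
\end{equation}
For $q\geqslant2$, Jensen's trace inequality gives $\Tr|\mathsf E_aY\mathsf E_a|^q\leqslant\Tr\mathsf E_a(Y^*Y)^{q/2}$. Moreover $\sum_a\E^{-a}\mathsf E_a\leqslant C\,\E^{-\hbar^2H}$. This proves the first part of \eqref{eq:Holder}, and shows that $\|1\|_q\leqslant C$ for all $q\geqslant1$.

For the second part, split the trace in $\langle Y_1\cdots Y_n\rangle$ into the windows $\hbar^2H\in[a,a+1)$. In each window we may insert $\mathsf E_a$ between all factors, and the Boltzmann weight is at most $\E^{-a}$. Now apply H\"older's inequality for Schatten norms and then for the sum over $a$, including a factor $1$ if $\sum_i1/q_i<1$.

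If $Y$ changes $\hbar^2H$ by at most $D$, then $t\mapsto\E^{\I t\hbar^2H}Y\E^{-\I t\hbar^2H}$ has exponential type at most $D$ and constant seminorm on the real line. Bernstein's inequality gives $\|[\hbar^2H,Y]\|_q\leqslant D\,\|Y\|_q$. Iterating it gives the bound used after \eqref{eq:KMS}.

\begin{thebibliography}{KKN97}
\bibitem[BG$^+$93]{BG93} D. Bernard, M. Gaudin, F. D. M. Haldane and V. Pasquier, \emph{Yang--Baxter equation in long-range interacting systems}, J. Phys. A \textbf{26} (1993) 5219.
\bibitem[BH24]{BH24} V. B. Bulchandani and H. Ha, \emph{Hydrodynamics of spin transport in the Haldane--Shastry chain}, Phys. Rev. B \textbf{110} (2024) 195439.
\bibitem[BK05]{BK05} J. Brundan and A. Kleshchev, \emph{Parabolic presentations of the Yangian $Y(\mathfrak{gl}_n)$}, Commun. Math. Phys. \textbf{254} (2005) 191.
\bibitem[GG12]{GG12} P. G\'erard and S. Grellier, \emph{Invariant tori for the cubic Szeg\H o equation}, Invent. Math. \textbf{187} (2012) 707.
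\bibitem[GK21]{GK21} P. G\'erard and T. Kappeler, \emph{On the integrability of the Benjamin--Ono equation on the torus}, Commun. Pure Appl. Math. \textbf{74} (2021) 1685.
\bibitem[GL26]{GL26} P. G\'erard and E. Lenzmann, \emph{The half-wave maps equation on $\mathbb T$: global well-posedness in $H^{1/2}$ and almost periodicity}, arXiv:2602.20895.
\bibitem[Gua05]{Gua05} N. Guay, \emph{Cherednik algebras and Yangians}, Int. Math. Res. Not. (2005) 3551.
\bibitem[Hal88]{Hal88} F. D. M. Haldane, Phys. Rev. Lett. \textbf{60} (1988) 635.
\bibitem[Hal91]{Hal91} F. D. M. Haldane, Phys. Rev. Lett. \textbf{66} (1991) 1529.
\bibitem[HH$^+$92]{HH92} F. D. M. Haldane, Z. N. C. Ha, J. C. Talstra, D. Bernard and V. Pasquier, Phys. Rev. Lett. \textbf{69} (1992) 2021.
\bibitem[HZ93]{HZ93} F. D. M. Haldane and M. R. Zirnbauer, Phys. Rev. Lett. \textbf{71} (1993) 4055.
\bibitem[HoZ98]{HoZ98} W. Hofstetter and W. Zwerger, \emph{Low temperature thermodynamics of inverse square spin models in one dimension}, arXiv:cond-mat/9804311.
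\bibitem[JLM26]{JLM26} Y. Jiang, J. Lamers and Y. Miao, \emph{Norms, overlaps and Yangian descendants for the Haldane--Shastry spin chain}, arXiv:2606.20168.
\bibitem[KKN97]{KKN97} A. N. Kirillov, A. Kuniba and T. Nakanishi, \emph{Skew Young diagram method in spectral decomposition of integrable lattice models}, Commun. Math. Phys. \textbf{185} (1997) 441.
\bibitem[Kos76]{Kos76} J. M. Kosterlitz, \emph{Phase transitions in long-range ferromagnetic chains}, Phys. Rev. Lett. \textbf{37} (1976) 1577.
\bibitem[LP04]{LP04} C. A. Le\'on and F. Perron, \emph{Optimal Hoeffding bounds for discrete reversible Markov chains}, Ann. Appl. Probab. \textbf{14} (2004) 958.
\bibitem[LS22]{LS22} J. Lamers and D. Serban, \emph{From fermionic spin-Calogero--Sutherland models to the Haldane--Shastry chain by freezing}, arXiv preprint (December 2022).
\bibitem[LZ04]{LZ04} S. L. Lukyanov and A. B. Zamolodchikov, \emph{Integrable circular brane model and Coulomb charging at large conduction}, J. Stat. Mech. (2004) P05003, arXiv:hep-th/0306188, Section~6.
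\bibitem[LZ13]{LZ13} S. L. Lukyanov and A. B. Zamolodchikov, \emph{Integrable boundary interaction in 3D target space: the `pillow-brane' model}, arXiv:1208.5259.
\bibitem[NT98]{NT98} M. Nazarov and V. Tarasov, \emph{Representations of Yangians with Gelfand--Zetlin bases}, J. Reine Angew. Math. \textbf{496} (1998) 181.
\bibitem[Pey03]{Pey03} S. Peysson, \emph{Finite temperature structure factor in the Haldane--Shastry spin chain}, arXiv:cond-mat/0302333.
\bibitem[Sha88]{Sha88} B. S. Shastry, Phys. Rev. Lett. \textbf{60} (1988) 639.
\bibitem[T\'ot93]{Tot93} B. T\'oth, \emph{Improved lower bound on the thermodynamic pressure of the spin $1/2$ Heisenberg ferromagnet}, Lett. Math. Phys. \textbf{28} (1993) 75.
\bibitem[TU97]{TU97} K. Takemura and D. Uglov, \emph{The orthogonal eigenbasis and norms of eigenvectors in the spin Calogero--Sutherland model}, J. Phys. A \textbf{30} (1997) 3685.
\bibitem[YS$^+$00]{YS00} T. Yamamoto, Y. Saiga, M. Arikawa and Y. Kuramoto, \emph{Exact dynamics of the $SU(K)$ Haldane--Shastry model}, arXiv:cond-mat/9912272.
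\bibitem[ZS15]{ZS15} T. Zhou and M. Stone, \emph{Solitons in a continuous classical Haldane--Shastry spin chain}, Phys. Lett. A \textbf{379} (2015) 2817.
\end{thebibliography}

\end{document}
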